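\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{setup}{Setup}
\newtheorem*{conjecture}{Conjecture}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\fp}{Fix}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\pgl}{PGL}
\DeclareMathOperator{\psl}{PSL}
\DeclareMathOperator{\psp}{PSp}
\DeclareMathOperator{\ssl}{SL}
\DeclareMathOperator{\agl}{AGL}
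\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Recognizing algebraic groups via BN-pairs]{Recognizing algebraic groups via BN-pairs of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an infinite simple group of finite Morley rank with a definable irreducible BN-pair of Tits rank at least $2$ is an algebraic group. No splitting, rank restriction, or inductive hypothesis is assumed. We also show that an infinite projective plane with a definable $2$-transitive group of finite Morley rank is the plane over an algebraically closed field.
\end{abstract}
\maketitle

\section{Introduction}

The Cherlin--Zilber conjecture asserts that every infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field. A standard way to recognize an algebraic group is to construct its building, that is, to find a BN-pair. For instance, Alt\i nel and Wiscons \cite{AW} recognize $\pgl_3$ from generic $4$-transitivity by constructing a projective plane on whose triangles the group is transitive. It has not been known whether such a construction always suffices. Theirs does because the lines of their plane have Morley rank $1$.

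We refer to \cite{BN} and \cite{ABC} for groups of finite Morley rank, and to \cite{AbBr} for buildings. A BN-pair is \emph{definable} if $B$ is definable. Its \emph{Tits rank} is the number of generators of its Coxeter group, always taken to be finite, and it is \emph{irreducible} if the Coxeter diagram is connected. Our subject is the following case of the Cherlin--Zilber conjecture.

\begin{conjecture}
An infinite simple group of finite Morley rank with a definable irreducible BN-pair of positive Tits rank is algebraic.
\end{conjecture}

Kramer, Tent, and Van Maldeghem \cite{KTVM} proved this for spherical BN-pairs of Tits rank at least $3$, where Tits' classification of buildings is available. In Tits rank $2$ the buildings are the generalized polygons, and these admit no such classification, even in finite Morley rank \cite{Te00}. Here the conjecture was known under any one of three further hypotheses: the polygon is Moufang \cite{KTVM}, its point rows and line pencils are strongly minimal \cite{TVM}, or the BN-pair is split \cite{Te03}. See \cite{Te26} for a recent survey. We remove these hypotheses.

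\begin{MainTheorem}\label{thm.A}
If $G$ is an infinite simple group of finite Morley rank with a definable irreducible BN-pair of Tits rank at least $2$, then $G$ is a simple algebraic group over an algebraically closed field.
\end{MainTheorem}

The substance of Theorem~\ref{thm.A} is geometric.

\begin{definition}
Let $m\ge 3$. A \emph{generalized $m$-gon} is a bipartite graph $\Gamma$ of diameter $m$ and girth $2m$ in which every vertex has at least three neighbors. The two types of vertices are \emph{points} and \emph{lines}, edges are \emph{chambers}, and circuits of length $2m$ are \emph{apartments}. Automorphisms are understood to preserve types. A group is \emph{strongly transitive} on $\Gamma$ if it is transitive on the pairs consisting of an apartment and one of its chambers.
\end{definition}

\begin{MainTheorem}\label{thm.B}
Suppose that a group $G$ of finite Morley rank acts faithfully, definably, and strongly transitively on an infinite generalized $m$-gon $\Gamma$. Then $m\in\{3,4,6\}$, and up to duality, $\Gamma$ is the projective plane, the symplectic quadrangle, or the split Cayley hexagon over an algebraically closed field $K$. Further, $G$ contains $\psl_3(K)$, $\psp_4(K)$, or $G_2(K)$, respectively, as a normal subgroup.
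\end{MainTheorem}

The analogue of Theorem~\ref{thm.B} for finite polygons was obtained in \cite{BVM} from the classification of the finite simple groups. For planes we can weaken the hypothesis, which gives a version of the Ostrom--Wagner theorem \cite{OW}.

\begin{MainTheorem}\label{thm.C}
Suppose that a group $G$ of finite Morley rank acts faithfully and definably on an infinite projective plane and is $2$-transitive on its points. Then the plane is $\mathbb{P}^2(K)$ for an algebraically closed field $K$, and $G$ contains $\pgl_3(K)$.
\end{MainTheorem}

We do not settle the conjecture in Tits rank $1$. That case concerns arbitrary simple $2$-transitive groups, among them the possible nonsplit sharply $2$-transitive groups discussed in \cite{Te26}.

The difficulty in Theorem~\ref{thm.B} is that the groups induced on point rows and line pencils are such unclassified $2$-transitive groups. We do not identify them in advance. Instead we study a maximal $2$-torus $T$. We show that $T$ fixes an apartment and nothing else, and that each vertex of this apartment has all of its neighbors fixed by a subtorus of corank $1$. Commutators with these subtori then give all root elations. The main inputs are the genericity theorems of Burdges and Cherlin \cite{BC}. Along the way we show, again with no inductive hypothesis, that reflections generate a subgroup of odd index in the Weyl group of $T$.

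Section~\ref{sec.Examples} has some examples, and Section~\ref{sec.Tori} treats tori and Weyl groups. Section~\ref{sec.Perm} develops the permutation group theory, and Section~\ref{sec.Recognition} gives the criterion that produces root elations. Theorems~\ref{thm.B}, \ref{thm.C}, and \ref{thm.A} are proved in Sections~\ref{sec.B}, \ref{sec.C}, and \ref{sec.A}.

\section{Examples}\label{sec.Examples}

Let $K$ be an algebraically closed field of characteristic not $2$. The first example is the model for the proof, and the others show what has to be excluded.

\begin{example}
Let $T$ be the group of diagonal $2$-elements of $\pgl_3(K)$. It fixes exactly the three vertices and the three sides of a triangle. Each side $\ell$ is fixed pointwise by a subtorus of corank $1$, whose centralizer induces $\pgl_2(K)$ on $\ell$.
\end{example}

\begin{example}
The group $\agl_1(K)\wr\sym(2)$ is strongly transitive on the grid $K\times K$, which is a generalized quadrangle except that each point is on only two lines. A maximal $2$-torus fixes a single point. This is why $m=4$ needs a separate argument in Proposition~\ref{prop.Apartment}.
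\end{example}

\begin{example}
Real Lie groups behave differently. A maximal $2$-torus of $\ssl_3(\mathbb{R})$ fixes no chamber of the real projective plane. A maximal $2$-torus of the collineation group of the octonion plane fixes exactly a triangle, but no nontrivial subtorus fixes a side pointwise.
\end{example}

\section{Tori and Weyl groups}\label{sec.Tori}

Through Section~\ref{sec.C} we work in a sufficiently saturated structure of finite Morley rank. This is harmless, since in Theorems~\ref{thm.B} and \ref{thm.C} we prove a first-order statement: the polygon is Moufang and $G$ contains its root elations. All actions are definable. Generic elements are generic over all parameters in use, and $d(A)$ denotes the definable hull of $A$.

\subsection{Tori}
A group has \emph{$2^\perp$ type} if it has no infinite elementary abelian $2$-subgroup. A \emph{torus} is a divisible abelian $2$-group $T\cong\Z(2^\infty)^r$, and $\pr T:=r$ is its Pr\"ufer rank. The corank of a subtorus refers to Pr\"ufer rank. Being divisible, a torus acts trivially on any finite set. A \emph{decent torus} is the definable hull of a divisible abelian torsion group; maximal decent tori are conjugate \cite{Ch}.

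We use the next fact without further mention. The first three items are standard \cite{BN,ABC}, the fourth is \cite[Theorem~1]{AlBu}, and the fifth is \cite[Theorem~3]{BC} together with its corollary.

\begin{fact}\label{fact.Tori}
Let $G$ be a group of finite Morley rank and $2^\perp$ type.
\begin{enumerate}
\item Sylow $2$-subgroups are conjugate and are finite extensions of maximal tori. Maximal tori are conjugate under $G^\circ$. A $2$-subgroup that normalizes a definable subgroup normalizes one of its maximal tori.
\item A definable quotient of $G$ has $2^\perp$ type. Its $2$-elements lift to $2$-elements, and its maximal tori are the images of those of $G$.
\item For a torus $R$, the groups $N(R)$ and $C(R)$ are definable, and $N(R)/C(R)$ is finite.
\item If $G$ is connected, then so is $C(R)$ for every torus $R$.
\item If $G$ is connected, then every $2$-element lies in a torus, and a $2$-element that centralizes a maximal torus belongs to it.
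\end{enumerate}
\end{fact}

\subsection{Generic elements of cosets}

\begin{fact}[{\cite[Theorems~1 and 2]{BC}}]\label{fact.Generic}
Let $G$ be a group of finite Morley rank.
\begin{enumerate}
\item If $G$ is connected and $g\in G$ is generic, then $d(g)$ contains a maximal decent torus of $G$. If $G$ also has $2^\perp$ type, then $d(g)$ is $2$-divisible.
\item If $G$ has $2^\perp$ type, $a\in G$ is a $2$-element, and $R$ is a maximal torus of $C(a)$, then the $G^\circ$-conjugates of $aC^\circ(a,R)$ cover a generic subset of $aG^\circ$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem.Coset}
Let $L$ be a connected definable subgroup of a group of $2^\perp$ type, and let $a$ be a $2$-element normalizing $L$. Suppose that some element of $aL$ centralizes a torus $R\le L$. Then $a$ centralizes an $L$-conjugate of $R$, and so does every generic element of $aL$.
\end{lemma}
\begin{proof}
Lifting torsion in $C_{L\langle a\rangle}(R)$, we find a $2$-element $b\in aL$ that centralizes $R$. Let $h\in aL$ be generic. We claim that some $L$-conjugate of $d(h)$ contains $b$ and $R$.

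Extend $R$ to a maximal torus $R_1$ of $C_L(b)$, and set $C:=C_L^\circ(b,R_1)$. By Fact~\ref{fact.Generic}(2), $h^g=bc$ for some $g\in L$ and $c\in C$. Replacing $g$ by a generic element of $gC$, we may assume that $(h,g)$ has rank at least $\rk L+\rk C$. This pair is interdefinable with $(c,g)$, so $c$ is generic in $C$. Thus $d(c)$ is $2$-divisible and contains $R_1$. If $q$ is the order of $b$, then $d(bc)\ge d(c^q)=d(c)$, and the claim follows.

The same argument shows that $d(h)$ contains an $L$-conjugate of $a$. Since $d(h)$ is abelian, we are done.
\end{proof}

\subsection{Reflections}
Let $G$ be connected of $2^\perp$ type, with maximal torus $T$. Its \emph{Weyl group} is $W=W(G):=N(T)/C(T)$. This acts faithfully on
\[V:=\operatorname{Hom}(\Z(2^\infty),T)\otimes_{\Z_2}\Q_2,\]
and subspaces of $V$ correspond to subtori of $T$. If $H\ge T$ is definable and connected, we regard $W(H)$ as a subgroup of $W$. For a subtorus $R$, the group $W(C(R))$ is the pointwise stabilizer of $R$.

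A \emph{reflection} is a nontrivial $s\in W$ that fixes a hyperplane pointwise. We write $T_s^+$ for the corresponding subtorus of corank $1$ and set $T_s^-:=[T,s]$. The only roots of unity in $\Q_2$ are $\pm1$, so $s$ has order $2$ and $W(C(T_s^+))=\langle s\rangle$. In particular, $T_s^+$ determines $s$.

\begin{fact}[\cite{CE}, see also \cite{DW}]\label{fact.CE}
A finite irreducible reflection group over $\Q_2$ is either the Weyl group of an irreducible root system in its natural representation, or $G_{24}\cong \Z/2\times\ssl_3(2)$ in dimension $3$.
\end{fact}

\begin{corollary}\label{cor.Three}
Let $s,s',t\in W$ be reflections such that $ss'$ is nontrivial of odd order. Then every quotient of $\langle s,s',t\rangle$ that identifies $s$ and $s'$ is abelian.
\end{corollary}
\begin{proof}
This is clear if $t$ commutes with $s$. Otherwise $\langle s,s',t\rangle$ is irreducible of rank $2$ or $3$ and is not a $2$-group. So it is $\sym(3)$, $\Z/2\times\sym(3)$, $\sym(4)$, $\Z/2\times\sym(4)$, or $G_{24}$. In each of these groups, the normal closure of a nontrivial element of odd order contains the commutator subgroup.
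\end{proof}

Reflections have been constructed under inductive hypotheses, using components of centralizers; see \cite{BB}. The next proposition needs no such hypothesis. Its first step adapts the method of \cite[Theorem~5]{BC}.

\begin{proposition}\label{prop.Reflections}
If $G$ is connected of $2^\perp$ type, then the subgroup $W_r$ generated by the reflections has odd index in $W$.
\end{proposition}
\begin{proof}
We first show that if $|W|$ is even, then $W$ contains a reflection. Take a counterexample of least Morley rank. Passing to $G/Z(G)$ leaves $W$ unchanged and factors out of $V$ a subspace on which $W$ is trivial. So $Z(G)$ is finite, and we may assume that $Z(G)=1$.

The stabilizer in $W$ of a nonzero vector is the Weyl group of a proper connected subgroup, so it has odd order. Hence $-1$ is the only involution of $W$. As $-1$ is not a reflection, $\pr T\ge2$. Let $a\in N(T)$ be a $2$-element inducing $-1$. It centralizes $E:=\{t\in T:t^2=1\}$, so $E$ normalizes a maximal torus $T'$ of $C(a)$. Since $a$ lies in a maximal torus of $G$, the torus $T'$ is maximal in $G$ and contains $a$. The image of $E$ in $N(T')/C(T')$ has order at most $2$, so some involution $i\in E$ centralizes $T'$. Now $C^\circ(i)$ is a proper subgroup containing $T$ and $T'$, hence $a$. It is a smaller counterexample, a contradiction.

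Next suppose that $w\in W-W_r$ and $w^2\in W_r$. Call a vector \emph{regular} if no reflection fixes it. It suffices to find an element of $wW_r$ that fixes a regular vector. Indeed, the stabilizer of that vector would be the Weyl group of a connected subgroup, of even order and without reflections.

Write $W_r=W_1\times\dots\times W_k$ and $V=V_0\oplus V_1\oplus\dots\oplus V_k$, where $W_r$ is trivial on $V_0$ and $W_i$ is an irreducible reflection group on $V_i$. Then $w$ permutes $V_1,\dots,V_k$ with orbits of size at most $2$, and we may treat the orbits separately. If $w$ swaps $V_i$ and $V_j$, modify $w$ by an element of $W_i$ so that $w^2$ is trivial on $V_i$. It then fixes $v+wv$ for any $v\in V_i$ that is regular for $W_i$.

Suppose that $w$ stabilizes $V_i$. If $W_i=G_{24}$, then $w$ induces an inner automorphism of $W_i$, because outer automorphisms move the character of $V_i$. So $w|_{V_i}\in\pm W_i=W_i$, and we can make $w$ trivial on $V_i$.

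Otherwise $V_i$ is absolutely irreducible and defined over $\Q$, so $w|_{V_i}=\lambda g$ with $\lambda\in\Q_2$ and $g$ a rational similitude normalizing $W_i$. If $\mu$ is the multiplier of $g$, then $\lambda^2\mu=\pm1$. Modifying by $W_i$, we may assume that $g$ preserves a Weyl chamber. If $g$ exchanged the lines of long and short roots, then $\mu$ would be $2$ or $3$ times a rational square. This is impossible, since none of $\pm2,\pm3$ is a square in $\Q_2$. Hence $w|_{V_i}=\pm\sigma$ for a diagram automorphism $\sigma$. Multiplying by the longest element of $W_i$ if necessary, we obtain a diagram automorphism. This fixes the sum of the positive roots, which is regular.
\end{proof}

\subsection{Unipotent $2$-groups}
A \emph{$2$-unipotent} group is a connected definable $2$-group of bounded exponent. The following lemma belongs to the even and mixed type theory of \cite{ABC}. We include a proof of the form that we need.

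\begin{lemma}\label{lem.Unipotent}
If a connected elementary abelian $2$-group $A$ acts definably on a connected group $H$ of $2^\perp$ type, then the action is trivial.
\end{lemma}
\begin{proof}
We show by induction on $\rk H$ that $A$ is normal in $H\rtimes A$. If $H$ is abelian, then $HA$ is solvable, so it has a unique maximal $2$-unipotent subgroup \cite[I, Section~8]{ABC}. This must be $A$. It follows that in general $A$ is normal as soon as it centralizes $H/Z(H)$. So we may assume that $Z(H)=1$ and that $A$ is nontrivial and faithful.

Let $k\in HA$ be an involution that centralizes $A$ but not $H$. By induction $A$ centralizes $C_H^\circ(k)$, so $A$ is the unique maximal $2$-unipotent subgroup of $C(k)$. Thus $C(k)$ normalizes $A$, and hence centralizes it.

Only finitely many elements of $A$ induce inner automorphisms of $H$. Choose nontrivial $a,b\in A$ such that $ab$ does not. For $h\in H$, the group $d(ab^h)$ contains an involution $k\in H\cup abH$. This $k$ commutes with $a$ and $b^h$, so it centralizes $A$ and $A^h$. It does not centralize $H$. Hence $A=A^h$.
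\end{proof}

\section{Permutation groups}\label{sec.Perm}

We use freely that $G^\circ$ is transitive on any $G$-orbit of Morley degree $1$. If $G$ is $2$-transitive on an infinite set, then the set has degree $1$ and $G^\circ$ is $2$-transitive as well; see \cite[Section~4.1]{AW}. Actions need not be faithful unless we say so.

\subsection{Fixed points of tori}
We start with a version of the orbit counting lemma.

\begin{lemma}\label{lem.Counting}
Let $G$ be a group of finite Morley rank that is transitive on $X$ and has finitely many orbits on $X^2$. Let $x\in X$, and let $h$ be generic in a coset of $G_x^\circ$ in $G_x$. Then $\fp(h)$ is finite, and some $G^\circ$-conjugate of $h$ is generic in $hG^\circ$. In particular, $G_x$ contains a maximal decent torus of $G$.
\end{lemma}
\begin{proof}
The set $\{(g,y)\in G_x\times X: y^g=y\}$ has rank $\rk G_x$, because this is so over each of the finitely many orbits of $G_x$. Hence $\fp(h)$ is finite. Let $g\in G^\circ$ be generic over $h$. Then $x^g$ has rank $\rk X$, and $h^g$ has rank $\rk G_x$ over $g$. So $(h^g,x^g)$ has rank $\rk G$. Since $x^g$ is algebraic over $h^g$, the element $h^g$ has rank $\rk G$. The last statement follows from Fact~\ref{fact.Generic}(1).
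\end{proof}

The next lemma is Witt's classical argument.

\begin{lemma}\label{lem.Witt}
Let $G$ be connected of $2^\perp$ type and transitive on $\Omega$, and suppose that a maximal torus $T$ has a fixed point. For each subtorus $R\le T$, every orbit of $C(R)$ on $\fp(R)$ meets $\fp(T)$, and it does so in a single orbit of $N_{C(R)}(T)$.
\end{lemma}
\begin{proof}
If $R$ fixes $\omega$, extend $R$ to a maximal torus of $G_\omega$. This torus is maximal in $G$, so it is conjugate to $T$ in $C(R)$. The second statement follows from the conjugacy of maximal tori in $C(R)_\omega$.
\end{proof}

\begin{lemma}\label{lem.Finite}
Let $G$ be connected of $2^\perp$ type, transitive on $X$, and with finitely many orbits on $X^2$. For a maximal torus $T$, the set $\fp(T)$ is finite and nonempty, and $C(T)$ fixes it pointwise.
\end{lemma}
\begin{proof}
The set is nonempty by Lemma~\ref{lem.Counting}. By Lemma~\ref{lem.Witt} with $R=1$, the group $N(T)$ has finitely many orbits on $\fp(T)^2$, and hence so does $C(T)$. Suppose that $C(T)$ has an infinite orbit $Y$ on $\fp(T)$. As $Y^2$ has degree $1$, it contains a unique generic orbit, which is invariant under interchanging coordinates. So some element of $C(T)$ swaps two points of $Y$, and we may take it to be a $2$-element. It then lies in $T$, which is absurd. Thus all orbits of the connected group $C(T)$ on $\fp(T)$ are points.
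\end{proof}

In this situation, $W$ acts on $\fp(T)$.

\begin{lemma}\label{lem.Curves}
In the setting of Lemma~\ref{lem.Finite}, assume that every two points are fixed by a common maximal torus. Let $S\le T$ be a subtorus of corank $1$, and set $L:=C(S)$. Then every $L$-orbit on $\fp(S)$ has the form $Y=x^L$ with $x\in\fp(T)$, and one of the following holds.
\begin{enumerate}
\item $W(L)$ fixes $x$, and $Y=\{x\}$.
\item $S=T_s^+$ for a reflection $s$ moving $x$, the set $Y$ is infinite, $L$ is $2$-transitive on $Y$, and $Y\cap\fp(T)=\{x,x^s\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $W(L)$ is trivial or is generated by a reflection. By Lemma~\ref{lem.Witt}, $Y\cap\fp(T)$ is a single $W(L)$-orbit. Applying that lemma to the $G$-orbits on $X^2$, we see that every $L$-orbit on $Y^2$ contains a pair from $Y\cap\fp(T)$. Since $L$ is connected, the result follows.
\end{proof}

\subsection{$2$-transitive groups}

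\begin{setup}
In this subsection, $H$ is a connected group of $2^\perp$ type acting $2$-transitively on an infinite set $X$. We assume that a maximal torus $T$ fixes two distinct points $x$ and $x'$, and we set $W:=W(H)$.
\end{setup}

Note that Lemma~\ref{lem.Curves} applies.

\begin{lemma}\label{lem.Exists}
Some reflection swaps $x$ and $x'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem.Witt}, $W$ is $2$-transitive on $\fp(T)$, so it induces a group of even order. By Proposition~\ref{prop.Reflections}, some reflection acts nontrivially. A conjugate of it swaps $x$ and $x'$.
\end{proof}

\begin{lemma}\label{lem.Odd}
If two reflections $s$ and $s'$ both swap $x$ and $x'$, then $ss'$ has odd order.
\end{lemma}
\begin{proof}
Otherwise, let $w$ be the involution of $\langle ss'\rangle$. It fixes $x$ and commutes with $s$. Its fixed space in $V$ has codimension $2$, while $ws$ is a reflection. Let $a\in N(T)$ be a $2$-element inducing $w$, and set $L:=C(T_s^+)$. Then $L\langle a\rangle$ acts $2$-transitively on $Y:=x^L$, and some element of $aL$ centralizes $T_{ws}^+$.

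Let $h$ be generic in $aL_x^\circ$. By Lemmas~\ref{lem.Counting} and \ref{lem.Coset}, $h$ has finitely many fixed points on $Y$ and centralizes an $L$-conjugate $R$ of $T_{ws}^+$. The torus $R$ permutes these fixed points, so it fixes $x$. After conjugating $h$ and $R$ by an element of $L_x^\circ$, we have $R\le T$.

Now $h$ normalizes $C_{L_x^\circ}(R)$, which contains $T$. By the Frattini argument, some $h'\in aL_x^\circ$ centralizes $R$ and normalizes $T$. Then $a^{-1}h'\in N_L(T)$ fixes $x$. Since $W(L)=\langle s\rangle$ and $s$ moves $x$, the element $a^{-1}h'$ centralizes $T$. So $w$ centralizes the corank $1$ subtorus $R$, a contradiction.
\end{proof}

The following proposition is our substitute for a classification of $2$-transitive groups.

\begin{proposition}\label{prop.Panel}
Suppose that $\fp(T)=\{x,x'\}$ and that only one reflection $s$ swaps $x$ and $x'$. Then $T_s^+$ acts trivially on $X$, and $H$ is $3$-transitive.
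\end{proposition}
\begin{proof}
By Lemma~\ref{lem.Curves}, the hypothesis on $s$ says that $T_s^+$ is the only subtorus of corank $1$ with infinitely many fixed points. This condition passes to the induced permutation group, so we may assume that $H$ is faithful. Note that $s$ is central in $W$. Thus $N(T)$ normalizes $T_s^-$ and centralizes its involution $j$.

Call an involution \emph{large} if it fixes more than two points. We show that there are no large involutions. Since $T_s^+$ has infinitely many fixed points, this will give $T_s^+=1$.

\smallskip
\noindent\emph{Claim 1. If $i\in T$ is large, then $s\in W(C^\circ(i))$.}

Set $D:=H_{x,x'}$, and let $W'$ be generated by the reflections other than $s$. Then $W=\langle s\rangle\times W_x$ and $W_r=\langle s\rangle\times W'$, so $|W_x:W'|$ is odd. By Lemmas~\ref{lem.Finite} and \ref{lem.Curves}, $D^\circ$ contains $C(T)$, and it contains $C(T_t^+)$ for each reflection $t\ne s$. As $D=D^\circ N_D(T)$, the index $|D:D^\circ|$ is odd.

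Consequently, if $i$ fixes two distinct points, then it lies in the connected component of their stabilizer, hence in a maximal torus fixing both. This torus is conjugate to $T$ in $C^\circ(i)$. So $C^\circ(i)$ is transitive on the $2$-element subsets of $\fp(i)$. Since $i$ is large, $C^\circ(i)$ is transitive on $\fp(i)$. By Lemma~\ref{lem.Witt}, some element of $W(C^\circ(i))$ swaps $x$ and $x'$. By Proposition~\ref{prop.Reflections}, so does some reflection in $W(C^\circ(i))$, and this reflection is $s$.

\smallskip
\noindent\emph{Claim 2. If $i\in T$ is large and $a$ is an involution commuting with $i$, then $a$ centralizes a $C^\circ(i)$-conjugate of $T_s^-$.}

Some element of $aC^\circ(i)$ normalizes $T$, and it centralizes or inverts $T_s^-$. By Claim~1, we can choose one that centralizes $T_s^-$. Now apply Lemma~\ref{lem.Coset}.

\smallskip
Suppose that there is a large involution $i$. If $j$ is large, take $i=j$. Since $H$ is faithful, $i$ swaps two points, so some conjugate $n$ of $i$ swaps $x$ and $x'$. Conjugating further by $D$, we may assume that $n$ normalizes $T$. Then $n$ commutes with $j$, and $n\ne j$.

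Assume first that $j$ is large. By Claim~2, some $C^\circ(j)$-conjugate of $n$ lies in the connected group $C(T_s^-)$, where it can be conjugated into $T$. Both conjugations fix $j$, so $T$ contains an $H$-conjugate of $j$ other than $j$. However, by the Frattini argument, $H$-conjugate elements of $T$ are $N(T)$-conjugate. This is a contradiction.

So $\fp(j)=\{x,x'\}$, and $T_s^-$ fixes exactly two points. Apply Claim~2 in a maximal torus containing the large involution $n$. It shows that $j$ centralizes a conjugate $R\le C^\circ(n)$ of $T_s^-$. The connected group $C(R)$ fixes both fixed points of $R$, and it contains $j$ and $n$. These points must then be $x$ and $x'$, which $n$ moves. We conclude that there are no large involutions.

Now $\pr T=1$, $W=\langle s\rangle$, and $\fp(j)=\{x,x'\}$. As above, for $z\ne x,x'$ the pair $(j,z)$ is conjugate to a pair $(n,x)$, where $n\in N(T)$ is an involution swapping $x$ and $x'$. All such $n$ are conjugate under $C(T)$, since the groups $T\langle n\rangle$ are Sylow $2$-subgroups of $N(T)$ and $nT$ is a single $T$-class. Hence $C(j)$ is transitive on $X-\{x,x'\}$. So is $C^\circ(j)$, which fixes $x$ and $x'$.
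\end{proof}

\subsection{Groups that are not of $2^\perp$ type}

\begin{lemma}\label{lem.Even}
Let $G$ be a connected group of finite Morley rank, not of $2^\perp$ type, in which every nontrivial normal subgroup has trivial centralizer. Then $G$ is a simple algebraic group in characteristic $2$. If $G$ acts primitively on an infinite set $X$ with finitely many orbits on $X^2$, then the point stabilizers are Zariski closed.
\end{lemma}
\begin{proof}
There is no nontrivial abelian normal subgroup, so $G$ has an infinite simple definable normal subgroup $H$ \cite[Chapter~7]{BN}. By Lemma~\ref{lem.Unipotent}, $H$ is not of $2^\perp$ type. By the main theorem of \cite{ABC}, it is an algebraic group over an algebraically closed field of characteristic $2$. A connected definable group of automorphisms of $H$ is inner \cite[Theorem~8.4]{BN}, so $G=H$.

By Wagner's theorem on fields of positive characteristic \cite{Wa}, the maximal algebraic tori of $G$ are its maximal decent tori. Thus $G_x$ contains one of them, by Lemma~\ref{lem.Counting}. Its $G_x$-conjugates generate a nontrivial closed subgroup. The normalizer of that subgroup is closed, proper, and contains the maximal subgroup $G_x$.
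\end{proof}

\begin{remark}\label{rem.Algebraic}
Lemmas~\ref{lem.Witt}--\ref{lem.Exists} also hold for algebraic actions of connected linear algebraic groups in characteristic $2$, reading ``algebraic torus'' for torus and ``dimension'' for Pr\"ufer rank. The properties of tori and Weyl groups that we used are then classical. Only the end of the proof of Lemma~\ref{lem.Finite} changes. The group induced by $C(T)$ on $Y$ is infinite and nilpotent, so it has an infinite center, and this gives infinitely many orbits on $Y^2$.
\end{remark}

\section{Preliminary recognition of Moufang polygons}\label{sec.Recognition}

Let $\Gamma$ be a generalized $m$-gon. We write $\Gamma(v)$ for the set of neighbors of $v$, and paths are not allowed to backtrack. Two vertices are \emph{opposite} if they are at distance $m$. We use the following elementary properties.
\begin{itemize}
\item Nonopposite vertices are joined by a unique shortest path. So the fixed subgraph of a group that fixes a chamber is connected.
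\item The ends of a path of length $m$ are opposite, and a path of length $m+1$ lies in a unique apartment.
\item Every vertex is opposite to some vertex of any given apartment.
\item For opposite $v$ and $v'$, the paths of length $m$ between them give a canonical bijection $\Gamma(v)\to\Gamma(v')$.
\end{itemize}

A \emph{root elation} for a path $(v_0,\dots,v_m)$ is an automorphism fixing $\Gamma(v_1),\dots,\Gamma(v_{m-1})$ pointwise. These automorphisms act freely on $\Gamma(v_0)-\{v_1\}$. The polygon is \emph{Moufang} if they act transitively for every such path.

\begin{fact}[\cite{KTVM}]\label{fact.KTVM}
Up to duality, an infinite Moufang polygon of finite Morley rank is the projective plane, the symplectic quadrangle, or the split Cayley hexagon over an algebraically closed field $K$.
\end{fact}

The root elations of these polygons generate $\psl_3(K)$, $\psp_4(K)$, and $G_2(K)$. Our criterion for the Moufang property follows the classical construction of elations as commutators of homologies. It holds for either meaning of ``torus.''

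\begin{proposition}\label{prop.Recognition}
Let a connected group $G$ act on $\Gamma$, where either $G$ has $2^\perp$ type or we are in the setting of Remark~\ref{rem.Algebraic}. Let $T$ be a maximal torus fixing a path $(v_0,\dots,v_m)$. Suppose that
\begin{enumerate}
\item there are distinct subtori $S_0,\dots,S_{m-1}$ of corank $1$ such that $S_k$ fixes $\Gamma(v_k)$ pointwise,
\item $L:=C(S_0)$ fixes $v_0$ and $v_m$ and is $2$-transitive on $\Gamma(v_0)$, and
\item $T$ fixes exactly two elements of $\Gamma(v_0)$.
\end{enumerate}
Then the root elations in $G$ for this path are transitive on $\Gamma(v_0)-\{v_1\}$.
\end{proposition}
\begin{proof}
The group $M:=(L_{v_1})^\circ$ contains $T$, fixes the path, and is transitive on $\Gamma(v_0)-\{v_1\}$. Set $U:=[M,T]$. Both $U$ and $Ud(T)$ are definable normal subgroups of $M$, so $M=UN_M(T)$ by the Frattini argument. Since $N_M(T)$ fixes the second $T$-fixed neighbor of $v_0$, the group $U$ is transitive on $\Gamma(v_0)-\{v_1\}$.

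Let $0<k<m$. Then $T=S_0S_k$ and $S_0$ is central in $M$, so $U=[M,S_k]$. The kernel of $M$ on $\Gamma(v_k)$ is normal in $M$ and contains $S_k$. Hence it contains $U$.
\end{proof}

\section{Theorem~\ref{thm.B}}\label{sec.B}

Let $G$ and $\Gamma$ be as in Theorem~\ref{thm.B}. Strong transitivity gives finitely many orbits on pairs of chambers. It also implies that $G_{v,v'}$ is $2$-transitive on $\Gamma(v)$ whenever $v$ and $v'$ are opposite. By a lemma of Tits, every nontrivial normal subgroup of a faithful strongly transitive group is transitive on chambers \cite[Section~6.2]{AbBr}.

\subsection{Initial analysis}

\begin{lemma}\label{lem.Reduce}
Every $\Gamma(v)$ is infinite, and $G^\circ$ is strongly transitive. If $G^\circ$ is not of $2^\perp$ type, then it is a simple algebraic group in characteristic $2$ with closed vertex stabilizers.
\end{lemma}
\begin{proof}
As $G^\circ$ is transitive on chambers, the set of chambers has degree $1$. Fix a chamber $c$. The chambers in a given relative position to $c$ form a set whose rank is the sum of the ranks of the sets $\Gamma(v)$ crossed by a minimal gallery. If $\Gamma(v)$ were finite for one type of vertex, then two relative positions would give sets of maximal rank. This is impossible. So every $\Gamma(v)$ is infinite, and the pairs of opposite chambers form a generic set of pairs. This set has degree $1$, so $G^\circ$ is transitive on it. That is, $G^\circ$ is strongly transitive.

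Suppose that two nontrivial normal subgroups $N_1$ and $N_2$ of $G^\circ$ commute. Both are transitive on chambers. The stabilizer of a point in $N_1$ is then nontrivial, but it fixes every point because it commutes with $N_2$. This is a contradiction. Vertex stabilizers are maximal parabolic subgroups of a BN-pair, hence maximal subgroups, so Lemma~\ref{lem.Even} gives the last statement.
\end{proof}

\begin{setup}
We replace $G$ by $G^\circ$. If $G$ is not of $2^\perp$ type, we work in the pure field and use algebraic tori, as in Remark~\ref{rem.Algebraic}. In either case, $T$ is a maximal torus and $W:=W(G)$.
\end{setup}

By Lemma~\ref{lem.Counting}, every torus $R$ fixes a chamber. So its fixed subgraph $\fp(R)$ is connected.

\subsection{A fixed apartment}

\begin{proposition}\label{prop.Apartment}
The torus $T$ fixes an apartment.
\end{proposition}
\begin{proof}
Suppose not. By Lemma~\ref{lem.Witt}, $N(T)$ is transitive on the vertices of each type in $\fp(T)$. Since $\fp(T)$ has no path of length $m+1$, the vertices of one type have valency $1$ in it. As $\fp(T)$ is connected, it has only one vertex $u$ of the other type. By duality, we may assume that $u$ is a point. Lemma~\ref{lem.Witt} now gives:
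\begin{equation}\label{eq.Transitive}
\text{for every torus $R$, the group $C(R)$ is transitive on the points of $\fp(R)$.}
\end{equation}

Let $R_0\le T$ be a maximal torus of the pointwise stabilizer of some apartment. Call a pair of opposite vertices $v,v'$ \emph{exceptional} if the maximal tori of $G_{v,v'}$ have larger Pr\"ufer rank than $R_0$. For a nonexceptional pair, these tori are conjugates of $R_0$. Applying Lemma~\ref{lem.Finite} to $G_{v,v'}^\circ$, we find:
\begin{equation}\label{eq.Finite}
\text{if $R_0$ fixes a nonexceptional pair $v,v'$, then $\fp(R_0)\cap\Gamma(v)$ is finite.}
\end{equation}
Every vertex of $\fp(R_0)$ has an opposite in $\fp(R_0)$. If there were no exceptional pairs, then $\fp(R_0)$ would be finite, and $T$ would fix it pointwise. So there is an exceptional pair $v,v'$.

Let $R$ be a maximal torus of $G_{v,v'}$. It fixes no apartment, so $\fp(R)$ has no path of length $m+1$. Thus $\fp(R)$ is a tree of diameter $m$. Its center is the middle vertex or edge of the path from $v$ to $v'$ in this tree, and $C(R)$ fixes the center pointwise. The path contains at least two points, so by \eqref{eq.Transitive} the center contains no point. Hence the center is a line, and by \eqref{eq.Transitive} again, every point of the path is adjacent to it. We conclude that $m=4$ and that $v$ and $v'$ are lines.

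In particular, no pair of opposite points is exceptional. By \eqref{eq.Finite}, each point of $\fp(R_0)$ is on finitely many lines of $\fp(R_0)$, and on at least two. The torus $T$ permutes those through $u$, so it fixes them. Apply Lemmas~\ref{lem.Exists} and \ref{lem.Curves} to $G_u^\circ$ acting on $\Gamma(u)$. We obtain a reflection $s$, induced by some $n\in G_u^\circ$, that moves a $T$-fixed line $\ell$ through $u$. Moreover, $T_s^+$ fixes infinitely many lines through $u$.

Choose a point $p\ne u$ on $\ell$ and a maximal torus $A$ of $G_{u,p}$. Conjugating both in $G_{u,\ell}$, we may assume that $A\le T$. Since $R$ fixes two collinear points, $\pr A\ge\pr R>\pr R_0$. So the maximal subtorus $A_0$ of $A\cap T_s^+$ satisfies $\pr A_0\ge\pr R_0$.

As $n$ centralizes $A_0$, this torus fixes the path $(p,\ell,u,\ell^n,p^n)$, whose ends are opposite points. That pair is not exceptional, so $A_0$ is conjugate to $R_0$. But $A_0$ fixes infinitely many lines through the point $u$, a contradiction.
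\end{proof}

\subsection{Fixed points}
Let $\Sigma$ be an apartment fixed by $T$. Now every two chambers are fixed by a common maximal torus, so Lemma~\ref{lem.Curves} applies to chambers, to points, and to lines. Also, for any subtorus $S\le T$, every vertex of $\fp(S)$ is opposite to a vertex of $\Sigma$ and so has at least two neighbors in $\fp(S)$.

\begin{proposition}\label{prop.Thin}
We have $\fp(T)=\Sigma$.
\end{proposition}
\begin{proof}
Otherwise some vertex $w$ has three neighbors in $\fp(T)$. Take a path of length $m-1$ in $\fp(T)$ from $w$ to a vertex $v$. Let $v'$ and $v''$ be two neighbors of $w$ in $\fp(T)$ that are off this path. Both are opposite to $v$.

By Lemmas~\ref{lem.Exists} and \ref{lem.Curves}, applied to $G_v^\circ$, some subtorus $S$ of corank $1$ fixes infinitely many neighbors of $v$. Call a vertex of $\fp(S)$ \emph{wide} if it has infinitely many neighbors in $\fp(S)$. A vertex of $\fp(S)$ that is opposite to a wide vertex is wide. So $v'$ and $v''$ are wide.

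The path $(v',w,v'')$ can be extended in $\fp(S)$ to a path of length $m$, with infinitely many choices for the vertex following $v''$. Different choices lead to different ends, since the girth is $2m$. All of these ends are opposite to $v'$. Thus there are infinitely many wide vertices.

On the other hand, by Lemma~\ref{lem.Curves}, $C(S)$ has finitely many orbits on the chambers of $\fp(S)$ and is $2$-transitive on each nontrivial orbit. If $z$ is wide, then two chambers containing $z$ lie in the same orbit. By $2$-transitivity, all chambers of that orbit contain $z$, so the orbit determines $z$. Thus there are only finitely many wide vertices, a contradiction.
\end{proof}

So $W$ acts on $\Sigma$. For a vertex $v$ of $\Sigma$, let $\sigma_v$ be the nontrivial automorphism of $\Sigma$ fixing $v$.

\begin{proposition}\label{prop.Homologies}
For each vertex $v$ of $\Sigma$, there is a reflection $s_v\in W(G_v^\circ)$ that induces $\sigma_v$ and for which $T_{s_v}^+$ fixes $\Gamma(v)$ pointwise.
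\end{proposition}
\begin{proof}
Lemma~\ref{lem.Exists} provides a reflection $s_v\in W(G_v^\circ)$ inducing $\sigma_v$, for each $v$.

Assume that $G$ has $2^\perp$ type. Suppose that $s'\ne s_v$ is another reflection in $W(G_v^\circ)$ inducing $\sigma_v$. By Lemma~\ref{lem.Odd}, $s_vs'$ has odd order. Let $u$ be a neighbor of $v$ in $\Sigma$. By Corollary~\ref{cor.Three}, $\langle s_v,s',s_u\rangle$ induces an abelian group on $\Sigma$. But $\langle\sigma_v,\sigma_u\rangle$ is dihedral of order $2m\ge6$. So $s_v$ is unique, and Proposition~\ref{prop.Panel} applies to $G_v^\circ$ acting on $\Gamma(v)$.

In the algebraic case we use Knop's theorem \cite{Kn}: a connected linear algebraic group that is $2$-transitive induces either $\pgl_{k+1}$ on $\mathbb{P}^k$ or an affine group on a vector space. Since $T$ has exactly two fixed points on $\Gamma(v)$, the induced action is that of $\pgl_2$ on $\mathbb{P}^1$. The torus $T_{s_v}^+$ fixes infinitely many points of it, hence all of them.
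\end{proof}

\subsection{Assembling the proof}
\begin{proof}[Proof of Theorem~\ref{thm.B}]
Let $(v_0,\dots,v_m)$ be a path in $\Sigma$, and set $S_k:=T_{s_{v_k}}^+$. The automorphisms $\sigma_{v_0},\dots,\sigma_{v_{m-1}}$ are distinct, so $S_0,\dots,S_{m-1}$ are distinct. The reflection $s_{v_0}$ fixes $v_0$ and $v_m$, so $C(S_0)$ fixes them by Lemma~\ref{lem.Curves}. Applied to $G_{v_0}^\circ$, the same lemma shows that $C(S_0)$ is $2$-transitive on $\Gamma(v_0)$, since $S_0$ fixes that set pointwise.

Thus Proposition~\ref{prop.Recognition} applies. Every path of length $m$ is conjugate to one in $\Sigma$, so $\Gamma$ is Moufang and $G$ contains all root elations. These generate a normal subgroup of the automorphism group of $\Gamma$, and Fact~\ref{fact.KTVM} completes the proof.
\end{proof}

\section{Theorem~\ref{thm.C}}\label{sec.C}

We use Baer's theorem \cite[Chapter~IV]{HP}: an involutory collineation of a projective plane is either a central collineation or fixes exactly a Baer subplane. In particular it has fixed points. A Baer subplane of an infinite plane is infinite, since its lines cover the plane.

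\begin{lemma}\label{lem.OnePoint}
Let $H$ be a connected group of $2^\perp$ type that acts on an infinite projective plane, transitively on points. Suppose that a maximal torus $T$ fixes exactly one point $x$. Then neither of the following can hold.
\begin{enumerate}
\item $H$ has finitely many orbits on pairs of points.
\item No subtorus of corank $1$ in $T$ fixes a point other than $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a counterexample with $\rk H$ minimal. We may assume that $H$ is faithful. We first show that $|H_x:H_x^\circ|$ is odd.

In case (1), let $h$ be generic in a coset of $H_x^\circ$ in $H_x$. By Lemma~\ref{lem.Counting} and Fact~\ref{fact.Generic}, $h$ has finitely many fixed points and centralizes a maximal torus $T'$. Then $x$ is the unique fixed point of $T'$, so $h\in C(T')\le H_x^\circ$. Thus $H_x$ is connected. In case (2), $H_x^\circ$ contains $C(T)$ and every $C(T_s^+)$. So the index is odd by the Frattini argument and Proposition~\ref{prop.Reflections}.

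Clearly $T\ne1$; let $t\in T$ be an involution. By the previous paragraph, each fixed point of $t$ is fixed by a maximal torus containing $t$. Hence $C^\circ(t)$ is transitive on the fixed points of $t$. So $t$ is not a central collineation, as $C(t)$ would fix its center. Thus $t$ fixes a Baer subplane, and $C^\circ(t)$ is a proper subgroup of $H$ that is transitive on the points of this subplane.

Condition (2) clearly passes to the subplane. So does (1): a group of $2^\perp$ type has finitely many classes of involutions, so $C(t)$ has finitely many orbits on the $t$-fixed pairs in each $H$-orbit. This contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.C}]
We may assume that $G$ is connected. It is transitive on chambers, and $G_\ell^\circ$ is $2$-transitive on each line $\ell$.

Suppose that $G$ contains an infinite elementary abelian $2$-subgroup $A$, which we may take to be definable and connected. If a nontrivial normal subgroup had a nontrivial centralizer $N$, then $N$ would be a definable regular normal subgroup. It would be connected and without involutions, so $A$ would centralize it by Lemma~\ref{lem.Unipotent}. Then $A$ would act freely on points, which is impossible. So Lemma~\ref{lem.Even} applies. By \cite{Kn}, the action is that of $\pgl_{k+1}(K)$ on $\mathbb{P}^k(K)$. The line of our plane through $x$ and $y$ is $G_{x,y}$-invariant, and its stabilizer is $2$-transitive on it. So it is the usual line, and $k=2$.

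Now let $G$ have $2^\perp$ type. Let $T$ be a maximal torus and $F$ its finite set of fixed points. By Lemma~\ref{lem.OnePoint}(1), $|F|\ge2$, so Lemma~\ref{lem.Curves} applies to points.

\smallskip
\noindent\emph{Claim. If a reflection $s$ swaps $x,x'\in F$, then the orbit $Y$ of $x$ under $C(T_s^+)$ lies in the line $\ell$ through $x$ and $x'$.}

By Lemma~\ref{lem.Exists}, some reflection $s'\in W(G_\ell^\circ)$ swaps $x$ and $x'$. By Lemma~\ref{lem.Odd}, $s$ and $s'$ are conjugate in $\langle s,s'\rangle$. This group stabilizes $\ell$, so $s\in W(G_\ell^\circ)$. Hence $Y\cap\ell$ is infinite by Lemma~\ref{lem.Curves}. By Proposition~\ref{prop.Panel}, $C(T_s^+)$ is $3$-transitive on $Y$, and the claim follows.

\smallskip
Suppose that $F$ lies in a line $\ell$. Then $T$ fixes no other line. Indeed, $N(T)$ is transitive on $F$, so otherwise there would be such a line through every point of $F$, and two of them would meet in a fixed point off $\ell$. Let $S\le T$ have corank $1$. By Lemma~\ref{lem.Curves} and the claim, $C(S)$ fixes $F$ pointwise or has an infinite orbit inside $\ell$. Either way it fixes $\ell$. By Lemma~\ref{lem.Witt}, $\ell$ is the only line fixed by $S$. This contradicts Lemma~\ref{lem.OnePoint}(2) for the dual plane.

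So $F$ is not collinear. If $s$ is a reflection moving a point of $F$, then the fixed points of $T_s^+$ form an infinite set that is covered by finitely many lines. They do not form a subplane, so $F$ contains no quadrangle. Thus all but one of the points of $F$ are collinear. As $W$ is transitive on $F$, the set $F$ is a triangle.

Let $\ell$ be a side and $p$ the opposite vertex. Since $\sym(3)$ is nonabelian, Lemmas~\ref{lem.Exists} and \ref{lem.Odd} and Corollary~\ref{cor.Three} show that exactly one reflection $s_\ell$ swaps the two vertices on $\ell$, and that it lies in $W(G_\ell^\circ)$. By Proposition~\ref{prop.Panel}, $T_{s_\ell}^+$ fixes every point of $\ell$, hence every line through $p$. By Lemma~\ref{lem.Curves} and the claim, $C(T_{s_\ell}^+)$ fixes $p$ and has $\ell$ as a $2$-transitive orbit.

The three subtori obtained in this way are distinct, so Proposition~\ref{prop.Recognition} applies to a path from $\ell$ to $p$ in the triangle. This gives a transitive group of elations for one incident point-line pair. As $G$ is transitive on such pairs, the plane is Moufang and $G$ contains all elations. Now apply Fact~\ref{fact.KTVM}.
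\end{proof}

\section{Theorem~\ref{thm.A}}\label{sec.A}

Let $G$ be as in Theorem~\ref{thm.A}. It remains to reduce to spherical buildings.

\begin{lemma}\label{lem.Spherical}
The Coxeter group of the BN-pair is finite.
\end{lemma}
\begin{proof}
For each Coxeter generator $r$, the group $P_r:=B\cup BrB$ is definable. Set $f_r:=\rk(P_r/B)$. If $w=r_1\cdots r_k$ is reduced, then $BwB/B$ has rank $f_{r_1}+\dots+f_{r_k}$. In an infinite irreducible Coxeter group, all powers of a Coxeter element are reduced \cite{Sp}. So if the Coxeter group is infinite, then every $f_r$ is $0$.

In that case $B^\circ=P_r^\circ$ for all $r$, so $B^\circ$ is normal in $G$, and $B$ is finite. Every finite subgroup of $G$ stabilizes a spherical residue of the building \cite[Section~12.3]{AbBr}, so the finite subgroups of $G$ have bounded order. However, $P_r$ has even order, and a connected group of finite Morley rank with an involution has an infinite, locally finite Sylow $2$-subgroup \cite{BBC}. This is a contradiction.
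\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.A}]
By Lemma~\ref{lem.Spherical}, the BN-pair is spherical. In Tits rank at least $3$, the result is then proved in \cite{KTVM}. In Tits rank $2$, the cosets of the two maximal parabolic subgroups containing $B$ form an infinite definable generalized $m$-gon, with $m\ge3$ by irreducibility. The simple group $G$ acts faithfully and strongly transitively on it. By Theorem~\ref{thm.B}, $G$ is $\psl_3(K)$, $\psp_4(K)$, or $G_2(K)$ for an algebraically closed field $K$.
\end{proof}

\end{document}
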